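# Fluctuation-induced first-order phase transitions in three dimensional quartic field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $n$-component $\Phi^4_3$ model with potential $P_0(\varphi)+\delta|\varphi|^4$, where the quartic form $P_0\ge0$ has flat directions. Landau theory predicts a continuous transition in the mass parameter, while physicists have long argued that fluctuations make it discontinuous. We prove a first-order transition for all small $\delta$, provided the Hessian of $P_0$ is nonzero along some flat direction. The result holds in infinite volume, uniformly as the lattice spacing tends to zero. It identifies the transition point, the latent heat and the jump of the order parameter to leading order. Examples include the cubic anisotropy model and the $U(N)\times U(N)$ linear sigma model. The proof combines a variational estimate, reminiscent of the entropy and transport method of Delgadino and Smith, with the infrared bound.

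## 1. Introduction

A system with an $n$-component order parameter is modelled near its transition by the formal density
$$
\frac1{\mathbf Z}\exp\Big(-\int_{\mathbb R^3}\Big(\frac12|\nabla\varphi|^2+\frac\mu2|\varphi|^2+P(\varphi)\Big)dx\Big)\prod_{x}d\varphi(x). \tag{1.1}
$$
Here $\mu$ plays the role of temperature, and $P$ is a quartic form on $\mathbb R^n$, positive away from the origin. With $\delta$ the minimum of $P$ on the unit sphere, we may write
$$
P=P_0+\delta|\cdot|^4,\qquad P_0\ge0,\qquad \mathcal Z:=\{P_0=0\}\neq\{0\}.
$$
Throughout, $P_0$ is fixed and $\delta$ is small.

To give meaning to (1.1), let $\Lambda_{L,a}$ be the torus of side $L$ and lattice spacing $a$, with $L/a$ even. Let $G_{a,m}$ be the kernel of $(m^2-\Delta)^{-1}$ on $a\mathbb Z^3$, and set
$$
c_1=G_{a,0}(0),\qquad c_2=\int_{a\mathbb Z^3}G_{a,1}^3,\qquad \mathbf R_{pq}=\frac16\sum_{i,j,k}\partial_{pijk}P\;\partial_{qijk}P .
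$$
With the usual one and two loop counterterms, the lattice measure is
$$
d\nu^\mu_{L,a}=\frac1{\mathbf Z^\mu_{L,a}}\exp\Big(-\int_{\Lambda_{L,a}}\Big(\frac12|\nabla\varphi|^2+\frac\mu2|\varphi|^2+P(\varphi)-\frac{c_1}2\operatorname{tr}P''(\varphi)+\frac{c_2}2\varphi\cdot\mathbf R\varphi\Big)\Big)\prod_x d\varphi(x). \tag{1.2}
$$
The order parameter is the spatial average $\bar\varphi$. The renormalized free energy is the concave function
$$
f_{L,a}(\mu)=-L^{-3}\log\big(\mathbf Z^\mu_{L,a}/\mathbf Z^0_{L,a}\big)-\tfrac n2c_1\mu ,
$$
whose derivative is half the expectation of $|\varphi(0)|^2-nc_1$. Two basic questions arise as $L\to\infty$:

- (Latent heat) Does the free energy develop a corner in $\mu$?
- (Order parameter) Does $|\bar\varphi|$ jump there?

Landau theory answers both in the negative, since the minimizers of $\frac\mu2|\varphi|^2+P(\varphi)$ leave the origin continuously at $\mu=0$. Following Coleman/Weinberg [9] and Halperin/Lubensky/Ma [17], who treated gauge fields, it was realized that fluctuations can reverse this answer. For scalar theories the prediction is that the transition is of first order when the renormalization group drives $P$ towards the boundary of the cone of positive forms. See Wallace [28], Bak/Krinsky/Mukamel [2], Rudnick [25] and Iacobson/Amit [18]. The same reasoning for the $U(N)\times U(N)$ model [23] underlies the Pisarski/Wilczek analysis [24] of the chiral transition. A first-order transition near the boundary of stability was observed numerically in [4].

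Near that boundary the mechanism is explicit [15, 1]. A constant field $z\in\mathcal Z$ gives the transverse modes the mass matrix $P_0''(z)$. Their fluctuations contribute $-\frac1{12\pi}\operatorname{tr}P_0''(z)^{3/2}$ to the free energy, which is cubic in $z$. Accordingly, we define
$$
\kappa=\frac1{12\pi}\max_{z\in\mathcal Z,\ |z|=1}\operatorname{tr}P_0''(z)^{3/2},\qquad v_\rho(s)=\frac\rho2s^2-\kappa s^3+s^4. \tag{1.3}
$$
At $\rho_*=\kappa^2/2$ we have $v_{\rho_*}(s)=s^2(s-\kappa/2)^2$. As $\rho$ decreases through $\rho_*$, the minimizer of $v_\rho$ on $[0,\infty)$ jumps from $0$ to
$$
s(\rho)=\tfrac18\big(3\kappa+\sqrt{9\kappa^2-16\rho}\big),\qquad s(\rho_*)=\kappa/2 .
$$
This calculation does not prove a transition, as an arbitrarily small error can round off a corner. Our main result shows that the corner survives.

**Theorem 1.1.** *Assume $\kappa>0$ and let $0<\eta<\min(1,\kappa^2/16)$. For every sufficiently small $\delta>0$ there is $a_0>0$ with the following property. Any sequence $(L,a)$ with $L\to\infty$ and $a\le a_0$ has a subsequence along which $f_{L,a}$ converges on $[0,\kappa^2/\delta]$ to a concave function $f$. This function is not differentiable at a point $\mu_c$, and*
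$$
\Big|\delta\mu_c-\frac{\kappa^2}2\Big|\le\eta,\qquad \Big|\delta^2\big(f'(\mu_c-)-f'(\mu_c+)\big)-\frac{\kappa^2}8\Big|\le\eta. \tag{1.4}
$$
*Moreover, for $\mu\in[0,\kappa^2/\delta]\setminus\{\mu_c\}$, along the same subsequence,*
$$
\liminf\ \nu^\mu_{L,a}\Big(\big|\,\delta|\bar\varphi|-s\,\big|\le\eta\Big)\ge1-\eta,\qquad s=\begin{cases}s(\delta\mu),&\mu<\mu_c,\\ 0,&\mu>\mu_c.\end{cases} \tag{1.5}
$$

The theorem covers both a fixed small lattice spacing and the continuum limit $a\to0$. Its hypothesis holds in the standard examples.

**Corollary 1.2.** *The conclusions of Theorem 1.1 hold in the following cases.*

1. *The cubic anisotropy model with $n\ge2$ and either sign of the anisotropy:*
$$
P_0=|\varphi|^4-\sum_i\varphi_i^4,\quad \kappa=\frac{2(n-1)}{3\pi};\qquad\qquad P_0=\sum_i\varphi_i^4-\frac{|\varphi|^4}n,\quad\kappa=\frac{n-1}{12\pi}\Big(\frac8n\Big)^{3/2}.
$$
2. *The $U(N)\times U(k)$ and $O(N)\times O(k)$ models with $N\ge k\ge2$, where $\varphi$ is a complex or real $N\times k$ matrix:*
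$$
P_0=\operatorname{tr}(\varphi^*\varphi)^2-\frac{|\varphi|^4}k,\qquad\kappa=\frac p{12\pi}\Big(\frac8k\Big)^{3/2}.
$$
*Here $p=k^2-1$ in the complex case and $p=k(k+1)/2-1$ in the real case.*

Indeed, in each case the unit vectors of $\mathcal Z$ form one orbit of the symmetry group, and $P_0$ is a sum of squares of quadratic forms. Linearizing these forms shows that the Hessian has a single nonzero eigenvalue. It equals $4$, $8/n$ and $8/k$, with multiplicity $n-1$, $n-1$ and $p$ respectively. In these examples the counterterms in (1.2) only shift $\mu$.

Three things are not claimed. We do not treat all couplings for which a first-order transition is predicted, only those with $\delta$ small. For $\mu>\mu_c$ we show that the order parameter is $o(\delta^{-1})$, not that it vanishes. Finally, we do not prove uniqueness of the continuum limit; the theorem applies to every limit point.

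Symmetry breaking was proved for $\Phi^4_2$ by Glimm/Jaffe/Spencer [16] and for $\Phi^4_3$ by Fröhlich/Simon/Spencer [13], see also Chandra/Gunaratnam/Weber [8]. First-order transitions in two dimensional field theory were constructed by Gawędzki [14] and Imbrie [19], for potentials whose competing wells are already present classically. On the lattice, first-order transitions are known for large entropy [20], strongly nonlinear interactions [11], and models close to a discontinuous mean field theory [5]. Biskup/Chayes/Kivelson [6] showed how Gaussian fluctuations select among degenerate ground states. We know of no earlier proof of a fluctuation-induced first-order transition in the quartic theory (1.1).

Our argument has a parallel in the work of Delgadino/Smith [10] on the large $N$ limit of the two dimensional linear sigma model. They compare the model to a Gaussian free field with a self-consistent mass and show that the relative entropy per unit volume stays bounded. Talagrand's inequality [26, 12] then gives a coupling with bounded $H^1$ cost per unit volume, which is negligible when shared among $N$ components. In our setting $\delta$ plays a role similar to that of $1/N$. In suitable units the order parameter has size $\delta^{-1/2}$, while the cost of transporting the remaining field to a free field stays bounded. The interaction therefore linearizes, with the self-consistent mass matrix $P_0''(z)$.

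The proof has two parts. In three dimensions the entropy diverges with the cutoff. In Section 2 we therefore use the adapted transport behind Lehec's proof of Talagrand's inequality [21], and remove its divergent part by the change of drift of Barashkov/Gubinelli [3]. We prove the resulting estimate in full, since it must be extensive in the volume and must tolerate the degenerate coercivity of $P$.

In Section 3 we compute the constraint effective potential, in the sense of [22], with a penalty that rules out phase mixtures. The infrared bound, used in the spirit of [5], shows that this penalty does not change the free energy. The free energy is then exactly the minimum of two restricted free energies, as in Pirogov/Sinai theory [29], and concavity forces them to cross transversally.

### 1.1. Notation

On a lattice of spacing $\epsilon$ we write $\int=\epsilon^3\sum$, and $\nabla,\Delta$ are the nearest neighbour gradient and Laplacian. The gradient and Hessian of $P$ are $P'$ and $P''$. Translation by $y$ is $\tau_y$, and $d(y)=\min(|y|,1)$, with $|y|$ the distance to $0$ on the torus. For random fields on a torus $\Lambda$ of volume $|\Lambda|$ we set
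$$
\langle X\rangle=|\Lambda|^{-1}\,\mathbb E\int_\Lambda X,\qquad\langle X,X'\rangle=\langle X\cdot X'\rangle,\qquad\|X\|_p=\langle|X|^p\rangle^{1/p}.
$$
A convolution operator is identified with its kernel, whose unnormalized norms are written $\|\cdot\|_{L^p}$. Its operator norm for $\|\cdot\|_p$ is at most its $L^1$ norm. Constants $C$, and those in $\lesssim$ and $O(\cdot)$, depend only on $P_0$, a fixed cutoff function, and fixed integrability exponents.

## 2. Ultraviolet Stability on the Torus

### 2.1. The Massive Gaussian Free Field

Let $a\le\delta\le1\le L$. Let $\Lambda$ be the torus of side $L/\delta$ and spacing $\epsilon=a/\delta$. Put $\rho=\delta\mu\in\mathcal I:=[0,\kappa^2]$ and change variables by
$$
\varphi(\delta x)=\delta^{-1}\big(z+\sqrt\delta\,\psi(x)\big),\qquad z=\delta\bar\varphi,\qquad\int_\Lambda\psi=0,\qquad \hat z:=z/\sqrt\delta .
$$
Let $w$ be the centered Gaussian field with independent components whose covariance $\mathcal C$ is the restriction of $(1-\Delta)^{-1}$ to mean zero functions. Wick products are taken relative to $c=\mathcal C(0)$. Set $c_0=\delta c_1=G_{\epsilon,0}(0)$ and $\gamma=\int\mathcal C^3$, and define
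$$
q(z)=\frac\rho2|z|^2+\frac{c-c_0}2\operatorname{tr}P''(z)+\frac{\delta(c_2-\gamma)}2z\cdot\mathbf Rz,
$$
$$
V(\psi)=\int_\Lambda\Big(\delta:\!P(\hat z+\psi)\!:+\frac{\delta^2\gamma}2(\hat z+\psi)\cdot\mathbf R(\hat z+\psi)+q(z)+\delta:\!q(\psi)\!:-\frac12:\!|\psi|^2\!:\Big).
$$
By Lemma A.2, the quadratic form $q$ has bounded coefficients. Substitution shows that the action in (1.2) equals
$$
\tfrac12\int(|\nabla\psi|^2+|\psi|^2)+V(\psi)+\tfrac n2\delta c\rho|\Lambda|,
$$
up to a constant independent of $z,\psi,\rho$. Hence the law $\nu$ of $(z,\psi)$ has density $e^{-V}/\mathbf Y(\rho)$ with respect to $dz\otimes\operatorname{Law}(w)$, where $\mathbf Y(\rho)=\int\mathbb Ee^{-V(w)}dz$. Moreover,
$$
\delta^3f_{L,a}(\rho/\delta)=-|\Lambda|^{-1}\log\frac{\mathbf Y(\rho)}{\mathbf Y(0)}+\frac n2\delta(c-c_0)\rho. \tag{2.1}
$$

We now decompose $w$ into scales. Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Set
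$$
S_j=\chi\big(4^{-j}(1-\Delta)\big),\qquad\Pi_j=S_j-S_{j-1},\qquad\Gamma_j=\mathcal C\,\Pi_j,\qquad J_j=\Gamma_j^{1/2}.
$$
Then $S_j=0$ for $j<0$, and $S_j=\mathrm{Id}$ for $j\ge j_*$, where $j_*$ is the least integer with $4^{j_*}\ge13\epsilon^{-2}$. The operator $\Pi_j$ is spectrally supported where $4^{j-1}<1-\Delta<4^{j+1}$.

Time runs over $[0,j_*+1]$. For $t\in[j,j+1)$ we write $J_t=J_j$ and $\Gamma_t=\Gamma_j$, and we always abbreviate $r=2^{-j}$. Let $B$ be a standard Brownian motion in $L^2(\Lambda;\mathbb R^n)$, with filtration $\mathcal F_t$. Define
$$
w_t=\int_0^tJ_s\,dB_s,\qquad\mathcal C_t=\int_0^t\Gamma_s\,ds,\qquad A_t=\delta:\!P''(w_t)\!:,\qquad\Theta_t=\delta:\!P'(w_t)\!:,
$$
with Wick products relative to $\mathcal C_t(0)$. All processes are frozen at the final time, where we drop the subscript. The processes $w_t,A_t,\Theta_t$ are martingales. Thus, when paired with an $\mathcal F_t$-measurable field, $w,A,\Theta$ may be replaced by $w_t,A_t,\Theta_t$.

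Lemma A.1 and hypercontractivity give, for $t\le j+3$,
$$
\|w_t\|_p\lesssim r^{-1/2},\qquad\|\Theta_t\|_p\lesssim\delta r^{-3/2},\qquad\|A_t\|_p\le Cp\,\delta r^{-1}, \tag{2.2}
$$
where the last constant is independent of $p$. Beyond this we need only the following averaging estimate.

**Lemma 2.1.** *Let $0\le j\le j_*$ and $s,t\le j+3$. Let $X,X'$ be Wick monomials in $w_t,w_s$ of degrees $\alpha,\beta$, and let $\Gamma$ be a kernel with $\|\Gamma\|_{L^1}\lesssim r^2$. Let $\zeta$ be the part of $X\,(\Gamma*X')$ in the Wiener chaoses of order at least two. Let $f$ be any random field.*

*(a) If $\alpha+\beta=4$, $\|f\|_{4/3}\le N$ and $\|f-\tau_yf\|_{4/3}\le Nd(y)^{1/2}$ for all $y$, then $|\langle\zeta,f\rangle|\lesssim r^{1/4}N$.*

*(b) If $\alpha+\beta=5$, $\|f\|_2\le N$ and $\|f-\tau_yf\|_2\le Nd(y)^{9/10}$ for all $y$, then $|\langle\zeta,f\rangle|\lesssim r^{1/25}N$.*

*Proof.* Let $i=\lfloor3j/5\rfloor$ and $R=2^{-i}$. By Wick's theorem, the component $\zeta^{(k)}$ in the $k$-th chaos is a finite linear combination of terms
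$$
\int\Gamma(y)\,\mathcal C_{s\wedge t}(y)^{(\alpha+\beta-k)/2}\,W_y(x)\,dy .
$$
Here $W_y(x)$ is a Wick monomial of degree $k$ in $w_t(x)$ and $w_s(x-y)$. Its covariance is a sum of products of $k$ translated kernels $\mathcal C_{t'}$ with $t'\le j+3$.

The variance of $S_iW_y$ is the integral of this covariance against the kernel $S_i*S_i$. By Lemma A.1, this kernel has $L^\infty$ norm $O(R^{-3})$ and $L^3$ norm $O(R^{-2})$. Apply Hölder's inequality, placing $\min(k,3)$ covariances in $L^3$ and the others in $L^\infty$. For $k\ge2$ this gives
$$
\|S_iW_y\|_2^2\lesssim r^{-k}(r/R)^{\min(k,3)}(j+1)^3 .
$$
With $b=r^{2-(\alpha+\beta)/2}$, Minkowski's inequality and hypercontractivity yield
$$
\|\zeta^{(k)}\|_4\lesssim b,\qquad\|S_i\zeta^{(k)}\|_4\lesssim b\,r^{\min(k,3)/5}(j+1)^{3/2}.
$$
Since $\int S_i=1$, we have
$$
\langle\zeta,f\rangle=\langle S_i\zeta,f\rangle+\int S_i(y)\langle\zeta,f-\tau_yf\rangle\,dy .
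$$
In case (a), $b=1$ and the two terms are $O(r^{2/5}(j+1)^{3/2}N)$ and $O(r^{3/10}N)$. In case (b), $b=r^{-1/2}$ and $k\ge3$ by parity. The two terms are then $O(r^{1/10}(j+1)^{3/2}N)$ and $O(r^{1/25}N)$. ∎

### 2.2. Adapted Transport

For a progressively measurable drift $u$, put $Z=\int J_tu_t\,dt$. This field has spatial mean zero. The Boué/Dupuis formula [7], in the form proved by Üstünel [27], states that
$$
-\log\mathbb Ee^{-\Phi(w)}=\inf_u\Big(\mathbb E\,\Phi(w+Z)+\frac{|\Lambda|}2\int\|u_t\|_2^2\,dt\Big) \tag{2.3}
$$
whenever $\Phi(w)\in L^p$ and $e^{-\Phi(w)}\in L^{p'}$ for some conjugate exponents $p,p'\in(1,\infty)$.

We call $u$ *admissible* if $\int\|u_t\|_2^2dt$ and $\|Z\|_4$ are finite. On a fixed lattice $V$ grows quartically, so only admissible drifts matter when $\Phi\ge V$. We write
$$
\Psi(u)=|\Lambda|^{-1}\mathbb EV(w+Z)+\frac12\int\|u_t\|_2^2\,dt .
$$

Let $Z^j=\int_j^{j+1}J_ju_t\,dt$. Since $S_iZ^j=0$ for $j\ge i+2$, the field $S_iZ$ is $\mathcal F_{i+2}$-measurable. In particular
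$$
Z^\flat_j:=\hat z+S_{j-2}Z
$$
is $\mathcal F_j$-measurable. Following [3], we introduce the renormalized drift and its cost,
$$
l_t=u_t+J_j\big(\Theta_t+A_tZ^\flat_j\big)\quad\text{for }t\in[j,j+1),\qquad D^2=\int\|l_t\|_2^2\,dt. \tag{2.4}
$$
Then $Z^j=H^j-T^j-Y^j$, where
$$
H^j=\int_j^{j+1}J_jl_t\,dt,\qquad T^j=\int_j^{j+1}\Gamma_j(A_tZ_j^\flat)\,dt,\qquad Y^j=\int_j^{j+1}\Gamma_j\Theta_t\,dt .
$$
Put $K^j=H^j-T^j$, and let $H,Y,K$ be the sums over $j$. Thus $Z=K-Y$, and $Y$ does not depend on $u$, $z$ or $\rho$.

The quantity $D^2/2$ is analogous to the entropy density of [10], and the bound on $H^j$ below to Talagrand's inequality. All errors will be measured by
$$
\mathcal E=1+|z|^4+D^2+\delta^2\|Z\|_4^4+\sum_{j\ge0}8^{-j}\|S_jZ\|_4^4 .
$$

**Lemma 2.2.** *Let $p_0=28/13$. For every admissible drift, every fixed $p<\infty$ and every matrix $\mathbf b$,*
$$
\|Y^j\|_p\lesssim\delta r^{1/2},\quad\|T^j\|_2\lesssim\delta^{1/2}r\mathcal E^{1/4},\quad\|H^j\|_2\lesssim rD,\quad\|K^j\|_2\lesssim r\mathcal E^{1/2}, \tag{2.5}
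$$
$$
\|Z-H\|_2\lesssim\delta^{1/2}\mathcal E^{1/4},\qquad\|(1-S_j)Z\|_2\lesssim r^{1/2}\mathcal E^{1/2}, \tag{2.6}
$$
$$
\|\Pi_jK\|_{p_0}\lesssim r^{3/4}\mathcal E^{1/2},\qquad\|Z\|_{p_0}\lesssim\mathcal E^{1/2}, \tag{2.7}
$$
$$
\|Z-\tau_yZ\|_2\lesssim d(y)^{1/2}\mathcal E^{1/2},\qquad\|K-\tau_yK\|_2\lesssim d(y)^{9/10}\mathcal E^{1/2}, \tag{2.8}
$$
$$
|\langle w,\mathbf b(Z-H)\rangle|\lesssim|\mathbf b|\,\delta^{1/2}\mathcal E^{1/4},\qquad|\langle w,\mathbf bH\rangle|\lesssim|\mathbf b|\,(\|H\|_2D)^{1/2}. \tag{2.9}
$$

*Proof.* We have $\|\Gamma_j\|_{L^1}\lesssim r^2$ and $\|Z_j^\flat\|_4\lesssim\delta^{-1/2}\mathcal E^{1/4}$, and $J_j$ has norm at most $2r$ on $L^2$. Together with (2.2) this gives (2.5). Summing over scales gives (2.6).

The last term of $\mathcal E$ gives $\|\Pi_jK\|_4\lesssim r^{-3/4}\mathcal E^{1/4}$. Interpolating with $\|\Pi_jK\|_2\lesssim r\mathcal E^{1/2}$, with weights $1/7$ and $6/7$, gives the first bound in (2.7). The second follows by summation.

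A field $X$ with the spectral support of $\Pi_j$ satisfies $\|X-\tau_yX\|_2\lesssim\min(1,|y|/r)\|X\|_2$. Hence (2.8) follows from (2.5).

For the first bound in (2.9), note that $\langle w,\mathbf bY\rangle=0$ by orthogonality of chaoses, while $\langle w,\mathbf bT^j\rangle=\langle w_{j+1},\mathbf bT^j\rangle$. For the second, sum over $j$ the estimate
$$
|\langle w_{j+2},\mathbf b\,\Pi_jH\rangle|\lesssim|\mathbf b|\,r^{-1/2}\min(\|H\|_2,rD).\qquad∎
$$

### 2.3. Uniform Ultraviolet Stability

We can now state the main estimate of this section. It is essential that the divergent constant $b_\Lambda$ does not depend on $z$.

**Proposition 2.3.** *There is a number $b_\Lambda$, depending only on $P$ and $\Lambda$, such that for all $z\in\mathbb R^n$, $\rho\in\mathcal I$ and admissible $u$,*
$$
\Psi(u)=b_\Lambda+q(z)+\frac1\delta\big\langle P(z+\sqrt\delta Z)\big\rangle+\frac{D^2-\|H\|_2^2}2+\big\langle w,(P''(z)-1)H\big\rangle+O(\delta^{1/12}\mathcal E). \tag{2.10}
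$$

*Proof.* Write $\simeq$ for equality up to $O(\delta^{1/12}\mathcal E)$ and a number independent of $u,z,\rho$. Put $\hat Z=\hat z+Z$. The binomial formula for Wick powers gives
$$
\delta\langle:\!P(w+\hat Z)\!:\rangle=\langle\Theta,Z\rangle+\tfrac12\langle\hat Z,A\hat Z\rangle+\delta\langle w,P'(\hat Z)\rangle+\delta^{-1}\langle P(z+\sqrt\delta Z)\rangle. \tag{2.11}
$$
Set $\sigma_t(y)=3\delta^2\mathcal C_t(y)^2\Gamma_t(y)$ and $\gamma_t=\int\sigma_t$. Then $\int\gamma_t\,dt=\delta^2\gamma$. For $t\in[j,j+1)$, Lemma A.1 gives
$$
\int|\sigma_t(y)|\,d(y)^\alpha dy\lesssim\delta^2r^\alpha,\qquad0\le\alpha\le1. \tag{2.12}
$$
Up to a constant, the counterterm in $V$ contributes
$$
\int\gamma_t\Big(\langle w,\mathbf RZ\rangle+\tfrac12\langle\hat Z,\mathbf R\hat Z\rangle\Big)dt. \tag{2.13}
$$

**Step 1.** We claim that
$$
\langle\Theta,Z\rangle+\tfrac12\langle\hat Z,A\hat Z\rangle\simeq\int\big\langle J_j(\Theta_t+A_tZ_j^\flat),u_t\big\rangle\,dt. \tag{2.14}
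$$
Let $\mathcal A(X,X')=\langle X,AX'\rangle$. By the martingale property, the left side minus the right side equals $\frac12\mathcal A(Z,Z)-\sum_j\mathcal A(S_{j-2}Z,Z^j)$. Telescoping gives
$$
\tfrac12\mathcal A(Z,Z)=\sum_i\mathcal A\big(\tfrac12(S_i+S_{i-1})Z,\Pi_iZ\big).
$$
Since $\Pi_iZ^j=0$ unless $|i-j|\le1$, the difference is
$$
\sum_{|i-j|\le1}\mathcal A\Big(\big(\tfrac12(S_i+S_{i-1})-S_{j-2}\big)Z,\ \Pi_iZ^j\Big).
$$
This is a combination, with bounded coefficients, of terms $\langle\Pi_kZ,A_{j+3}\Pi_iZ^j\rangle$ with $|i-j|,|k-j|\le1$.

Insert $Z=K-Y$ and $Z^j=K^j-Y^j$. Terms with two factors of $Y$ are constants. Mixed terms are $O(\delta^2r^{1/2}\mathcal E^{1/2})$ by (2.5). The remaining terms are bounded by
$$
\|A_{j+3}\|_{28}\,\|\Pi_kK\|_{p_0}\,\|K^j\|_2\lesssim\delta r^{3/4}\mathcal E .
$$
Summing over $j$ proves (2.14).

Now add $\frac12\int\|u_t\|_2^2dt$ to (2.14) and complete the square. The result is
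$$
\tfrac12D^2-\tfrac12\int\|J_j(\Theta_t+A_tZ_j^\flat)\|_2^2\,dt .
$$
The term quadratic in $\Theta_t$ is a constant. After adding (2.13), we are left with $\frac12D^2+\int(\mathrm I_t+\frac12\mathrm{II}_t)\,dt$, where
$$
\mathrm I_t=\gamma_t\langle w,\mathbf RZ\rangle-\langle A_t(\Gamma_j\Theta_t),Z_j^\flat\rangle,\qquad
\mathrm{II}_t=\gamma_t\langle\hat Z,\mathbf R\hat Z\rangle-\langle A_tZ_j^\flat,\Gamma_j(A_tZ_j^\flat)\rangle .
$$

**Step 2.** We show that $\int\mathrm I_t\,dt\simeq0$. The constant $\hat z$ does not contribute, by parity. Replacing $Z$ by $K$ changes $\mathrm I_t$ by a constant.

There are six double contractions between $A_t$ and $\Theta_t$. By the definition of $\mathbf R$,
$$
A_t(\Gamma_j\Theta_t)=\mathbf R\,\sigma_t*w_t+\zeta_t,
$$
with $\zeta_t$ in the third and fifth chaoses. Lemma 2.1(b) and (2.8) give $|\langle\zeta_t,S_{j-2}K\rangle|\lesssim\delta^2r^{1/25}\mathcal E^{1/2}$. Since $\sigma_t$ is even, what remains is
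$$
\gamma_t\sum_{i\ge j-1}\langle\mathbf Rw_{i+2},\Pi_iK\rangle+\int\sigma_t(y)\big\langle\mathbf Rw_t,(1-\tau_y)S_{j-2}K\big\rangle\,dy .
$$
By (2.5), (2.8) and (2.12), this is $O(\delta^2r^{2/5}\mathcal E^{1/2})$. Both bounds are summable in $j$.

**Step 3.** We show that $\int\mathrm{II}_t\,dt\simeq0$. Write
$$
\langle A_tZ_j^\flat,\Gamma_j(A_tZ_j^\flat)\rangle=\int\Gamma_j(y)\big\langle A_tZ_j^\flat,(\tau_yA_t)(\tau_yZ_j^\flat)\big\rangle\,dy .
$$
Replacing $\tau_yZ_j^\flat$ by $Z_j^\flat$ costs at most
$$
\|A_t\|_8^2\,\|Z_j^\flat\|_4\int|\Gamma_j(y)|\,\|Z-\tau_yZ\|_2\,dy\lesssim\delta^{3/2}r^{1/2}\mathcal E .
$$
Wick's theorem gives $A_t(\Gamma_jA_t)=\gamma_t\mathbf R+\zeta'_t$, with $\zeta_t'$ in the second and fourth chaoses. Lemma 2.1(a) applies to $f=Z_j^\flat\otimes Z_j^\flat$ with $N=C\delta^{-1}\mathcal E$. It bounds the contribution of $\zeta'_t$ by $C\delta r^{1/4}\mathcal E$. Finally, (2.6) gives
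$$
\big|\gamma_t\big(\langle\hat Z,\mathbf R\hat Z\rangle-\langle Z_j^\flat,\mathbf RZ_j^\flat\rangle\big)\big|\lesssim\delta^{3/2}r^{1/2}\mathcal E .
$$
All three bounds are summable.

**Step 4.** We show that $\delta\langle w,P'(\hat Z)\rangle\simeq\langle w,P''(z)H\rangle$. Telescoping once more,
$$
\delta P'(\hat Z)=\delta P'(\hat z)+P''(z)Z+\sum_jf_j\,\Pi_jZ,
$$
where
$$
f_j=\int_0^1P''\big(z+\sqrt\delta(S_{j-1}Z+s\Pi_jZ)\big)\,ds-P''(z).
$$
The constant pairs to zero with $w$, and the linear term is handled by (2.9). It remains to estimate $\langle w_{j+2},f_j\Pi_j(K-Y)\rangle$.

With $X_j=\sqrt\delta(|S_jZ|+|S_{j-1}Z|)$ we have $|f_j|\lesssim X_j(|z|+X_j)$. The last two terms of $\mathcal E$ therefore give
$$
\|f_j\|_2\lesssim\min(1,\sqrt\delta\,r^{-3/4})\,\mathcal E^{1/2}\le\delta^{1/12}r^{-1/8}\mathcal E^{1/2}.
$$
Hence the term with $K$ is at most
$$
\|w_{j+2}\|_{28}\,\|f_j\|_2\,\|\Pi_jK\|_{p_0}\lesssim\delta^{1/12}r^{1/8}\mathcal E .
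$$
For the term with $Y$, note that $\Pi_jY=\sum_{|i-j|\le1}\int_i^{i+1}\Pi_j\Gamma_i\Theta_s\,ds$ and that $w_{j+2}\otimes\Pi_jY$ is centered. By (2.8), $\|f_j-\tau_yf_j\|_{4/3}\lesssim d(y)^{1/2}\mathcal E$. Lemma 2.1(a) thus bounds this term by $C\delta r^{1/4}\mathcal E$.

**Step 5.** By (2.6), (2.7) and (2.9), the last two terms of $V$ contribute
$$
-\langle w,Z\rangle-\tfrac12\|Z\|_2^2+O(\delta\mathcal E)\simeq-\langle w,H\rangle-\tfrac12\|H\|_2^2 .
$$
Combining this with (2.11) and Steps 1 to 4 proves (2.10). ∎

For the upper bound on the free energy we need to invert the change of drift.

**Lemma 2.4.** *Let $|z|\lesssim1$, and let $l$ be a progressively measurable drift with $D\lesssim1$ and $\|H\|_8\lesssim1$. Then (2.4) has an admissible solution $u$, for which $\|Z-H\|_4\lesssim\sqrt\delta$ and $\mathcal E\lesssim1$.*

*Proof.* Since $Z_j^\flat$ depends only on $u$ before time $j$, equation (2.4) defines $u$ recursively. Moreover,
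$$
Z_j^\flat=\hat z+S_{j-2}\Big(H-Y-\sum_{i<j}T^i\Big).
$$
Put $\alpha_j=16(j+1)^2$ and $1/\beta_j=1/8+\sum_{0\le i\le j}1/\alpha_i$, so that $4<\beta_j\le8$. By Hölder's inequality and (2.2),
$$
\|T^j\|_{\beta_j}\lesssim\delta\alpha_j2^{-j}\|Z_j^\flat\|_{\beta_{j-1}}\lesssim\delta\alpha_j2^{-j}\Big(\delta^{-1/2}+\sum_{i<j}\|T^i\|_{\beta_i}\Big).
$$
Since $\sum_j\alpha_j2^{-j}<\infty$, the discrete Gronwall inequality gives $\sum_j\|T^j\|_4\lesssim\sqrt\delta$. Together with $\|Y\|_4\lesssim\delta$, this proves the lemma. ∎

## 3. The Phase Transition in Infinite Volume

### 3.1. The Infrared Bound

Conditioning on $z$ alone would produce a convex effective potential, because of phase mixtures. We suppress these by means of the functional
$$
F(\psi)=\sum_{j\ge0}8^{-j}\int_\Lambda|S_j\psi|^4 .
$$

**Lemma 3.1.** *For all $\rho$ and all $M\ge1$, we have $\nu(F>M|\Lambda|)\le C/M$.*

*Proof.* The measure (1.2) has a nearest neighbour Gaussian interaction and the same single site potential at each point of an even torus. Gaussian domination [13] therefore applies: for every mean zero $g:\Lambda\to\mathbb R^n$,
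$$
\int\exp\Big(\int g\cdot\psi\Big)d\nu\le\exp\Big(\frac12\int g\cdot(-\Delta)^{-1}g\Big). \tag{3.1}
$$
By (A.1), each component of $S_j\psi(x)$ is sub-Gaussian with variance parameter $O(2^j)$. Thus $\int F\,d\nu\lesssim|\Lambda|\sum_j8^{-j}4^j$, and Markov's inequality concludes the proof. ∎

For $M\ge1$ we define the penalized effective potential
$$
\mathcal U(z,\rho)=-|\Lambda|^{-1}\log\mathbb E\exp\Big(-V(w)-\big(F(w)-M|\Lambda|\big)_+\Big)-b_\Lambda+\frac n{24\pi}.
$$
By (2.3), it is the infimum over admissible drifts of
$$
\Psi_M(u):=\Psi(u)+\mathbb E\big(|\Lambda|^{-1}F(w+Z)-M\big)_+-b_\Lambda+\frac n{24\pi}.
$$

### 3.2. Bounds on the Transport Cost and the Effective Potential

The next lemma shows that nearly optimal drifts have bounded cost per unit volume. It is our counterpart of the entropy density bound of [10].

**Lemma 3.2.** *For $\delta$ small, depending only on $P_0$, every admissible drift satisfies $\Psi_M(u)\ge\mathcal E/C-C-M$. In particular,*
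$$
\mathcal U(z,\rho)\ge|z|^4/C-C-M. \tag{3.2}
$$

*Proof.* Since $P_0\ge0$ and $Z$ has mean zero, Jensen's inequality and the triangle inequality give
$$
\delta^{-1}\langle P(z+\sqrt\delta Z)\rangle\ge\|z+\sqrt\delta Z\|_4^4\ge\big(|z|^4+\delta^2\|Z\|_4^4\big)/C .
$$
Since $\|S_jw\|_4^4\lesssim4^j$, the penalty is at least $\frac18\sum_j8^{-j}\|S_jZ\|_4^4-C-M$. Together with $D^2/2$, these terms control $\mathcal E$.

By (2.6), for every $i\ge0$,
$$
\|H\|_2\lesssim2^{3i/4}\mathcal E^{1/4}+2^{-i/2}\mathcal E^{1/2}.
$$
Choosing $2^i$ comparable to $\mathcal E^{1/5}$ gives $\|H\|_2\lesssim\mathcal E^{2/5}$. By (2.9), it follows that
$$
|q(z)|+\|H\|_2^2+|\langle w,(P''(z)-1)H\rangle|\lesssim\mathcal E^{19/20}.
$$
Insert these bounds in (2.10), apply Young's inequality, and take $\delta$ small. ∎

Once the cost is bounded, the problem becomes Gaussian. For a symmetric matrix $\mathbf m$, put
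$$
\mathcal G_{\mathbf m}(l)=\tfrac12D^2+\langle w,(\mathbf m-1)H\rangle+\tfrac12\langle H,(\mathbf m-1)H\rangle .
$$
Let $\omega(\xi)$ be the symbol of $-\Delta$, with $\xi$ ranging over the dual lattice of $\Lambda$. For $\mathbf m\ge0$, define
$$
\Omega_\Lambda(\mathbf m)=\frac1{2|\Lambda|}\sum_{\xi\ne0}\operatorname{tr}\Big(\log\frac{\omega+\mathbf m}{\omega+1}-\frac{\mathbf m-1}{\omega+1}\Big).
$$

**Lemma 3.3.** *For $\mathbf m\ge0$, every progressively measurable $l$ with $D<\infty$ satisfies $\mathcal G_{\mathbf m}(l)\ge\Omega_\Lambda(\mathbf m)$. If $|\mathbf m|\lesssim1$, equality holds for a drift with $D\lesssim1$ and $\|H\|_8\lesssim1$.*

*Proof.* The inequality is (2.3) for $\Phi(\psi)=\frac12\int:\!\psi\cdot(\mathbf m-1)\psi\!:$. The integrability hypothesis holds because $\omega(\xi)>0$ for $\xi\ne0$.

Equality is attained by the Föllmer drift [21, Section 2]. This drift is $J_t$ applied to the gradient of $x\mapsto\log\mathbb Ee^{-\Phi(x+w-w_t)}$, evaluated at the current position. For it, $D^2/2$ equals the relative entropy per unit volume of the tilted Gaussian law:
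$$
D^2=\frac1{|\Lambda|}\sum_{\xi\ne0}\operatorname{tr}\Big(\frac{1-\mathbf m}{\omega+\mathbf m}+\log\frac{\omega+\mathbf m}{\omega+1}\Big).
$$
The summand is $O(\min(\omega^{-1},\omega^{-2}))$, so $D\lesssim1$ by (A.1). Since $\Phi$ is quadratic and translation invariant, $H$ is a centered stationary Gaussian field. Hence $\|H\|_8\lesssim\|H\|_2\lesssim D$. ∎

Fix a unit vector $\mathbf e\in\mathcal Z$ attaining the maximum in (1.3).

**Proposition 3.4.** *Let $\theta>0$, and let $M$ be sufficiently large depending on $\theta$. If $\delta$, $\epsilon$ and $|\Lambda|^{-1}$ are sufficiently small depending on $\theta$ and $M$, then for all $\rho\in\mathcal I$,*
$$
\mathcal U(z,\rho)\ge\min\{v_\rho(|z|),1\}-\theta\qquad\text{for all }z, \tag{3.3}
$$
$$
\mathcal U(z,\rho)\le v_\rho(s)+\theta\qquad\text{if }0\le s\le\kappa\text{ and }|z-s\mathbf e|\le\delta. \tag{3.4}
$$

*Proof.* Write $o(1)$ for terms that vanish as $\delta,\epsilon,|\Lambda|^{-1}\to0$ with $M$ fixed, uniformly in the other parameters. If $z'\in\mathcal Z$, then $z'$ minimizes $P_0$, so $\mathbf m=P_0''(z')\ge0$. For such $z'$ in a bounded set, Lemma A.2 gives
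$$
q(z')+\Omega_\Lambda(\mathbf m)+\frac n{24\pi}=\frac\rho2|z'|^2-\frac{\operatorname{tr}\mathbf m^{3/2}}{12\pi}+o(1). \tag{3.5}
$$

**Step 1.** We prove (3.3), assuming as we may that $\mathcal U(z,\rho)\le1$. Choose $u$ with $\Psi_M(u)\le\mathcal U(z,\rho)+\delta$. By Lemma 3.2, $\mathcal E\le C_M$.

Since $P\ge0$ and $z$ is bounded, for every $x\in\mathbb R^n$,
$$
P(z+x)\ge P(z)+P'(z)\cdot x+\tfrac12x\cdot P''(z)x-C_M\min(|x|^3,|x|^2).
$$
The minimum is at most $|x|^{p_0}$. Take $x=\sqrt\delta Z$ and average. The linear term vanishes, so (2.6) and (2.7) give
$$
\delta^{-1}\langle P(z+\sqrt\delta Z)\rangle\ge\delta^{-1}P_0(z)+|z|^4+\tfrac12\langle H,P''(z)H\rangle-C_M\delta^{1/13}.
$$
Dropping the penalty and using (2.10), we obtain
$$
\mathcal U(z,\rho)\ge\delta^{-1}P_0(z)+|z|^4+q(z)+\mathcal G_{P''(z)}(l)+\frac n{24\pi}-o(1). \tag{3.6}
$$
All terms on the right except the first are bounded, so $P_0(z)\le C_M\delta$. By compactness there is $z'\in\mathcal Z$ with $|z-z'|=o(1)$. With $\mathbf m=P_0''(z')$, the bound (2.9) and Lemma 3.3 give
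$$
\mathcal G_{P''(z)}(l)=\mathcal G_{\mathbf m}(l)+o(1)\ge\Omega_\Lambda(\mathbf m)+o(1).
$$
By homogeneity, $\operatorname{tr}\mathbf m^{3/2}\le12\pi\kappa|z'|^3$. Now (3.5) and (3.6) imply (3.3).

**Step 2.** We prove (3.4). Let $z'=s\mathbf e$ and $\mathbf m=P_0''(z')$. Take the optimal $l$ from Lemma 3.3 and the corresponding $u$ from Lemma 2.4. Since $P_0(z)=O(\delta^2)$ and $\|Z\|_4\lesssim1$, Taylor's formula gives
$$
\delta^{-1}\langle P(z+\sqrt\delta Z)\rangle=s^4+\tfrac12\langle H,\mathbf mH\rangle+O(\sqrt\delta).
$$
By (2.10) and (3.5), $\Psi_M(u)$ equals $v_\rho(s)+o(1)$ plus the penalty.

To bound the penalty, use $F(w+Z)\le8F(w+H)+8F(Z-H)$. The random variable $F(w+H)/|\Lambda|$ has $L^2$ norm at most $\sum_j8^{-j}\|S_j(w+H)\|_8^4\lesssim1$. Also $\mathbb EF(Z-H)\lesssim\delta^2|\Lambda|$. Since $(x-M)_+\le x^2/M$, the penalty is at most $C/M+C\delta^2$. This proves (3.4). ∎

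### 3.3. Proof of the Main Theorem

*Proof of Theorem 1.1.* We choose $\theta$ small depending on $\kappa$ and $\eta$, as specified below. We then take $M$ so large that Proposition 3.4 applies and the probability in Lemma 3.1 is at most $\eta/2$. Finally we take $\delta$ and $a_0/\delta$ small, with $\delta<\kappa/8$, and let $L\to\infty$.

**Step 1.** For a Borel set $B\subset\mathbb R^n$, define the restricted free energy
$$
g_B(\rho)=-|\Lambda|^{-1}\log\int_Be^{-|\Lambda|\,\mathcal U(z,\rho)}dz,\qquad g=g_{\mathbb R^n}.
$$
It is concave in $\rho$, because $V$ is affine in $\rho$ while the penalty and $b_\Lambda$ do not depend on $\rho$.

The penalty vanishes on an event of $\nu$-probability at least $1-\eta/2$. It therefore changes $\mathbf Y(\rho)$ by a factor between $1/2$ and $1$. By (2.1),
$$
\delta^3f_{L,a}(\rho/\delta)=g(\rho)-g(0)+\tfrac n2\delta(c-c_0)\rho+O(|\Lambda|^{-1}). \tag{3.7}
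$$
For the same reason,
$$
\nu(z\in B)\le\eta/2+e^{-|\Lambda|(g_B(\rho)-g(\rho))}. \tag{3.8}
$$
Use (3.3) on a large ball and (3.2) outside it. For large $L$ this gives
$$
g_B(\rho)\ge\min\Big\{\inf_{z\in B}v_\rho(|z|),\,1\Big\}-2\theta. \tag{3.9}
$$
Likewise, (3.4) gives, for large $L$,
$$
g_B(\rho)\le v_\rho(s)+2\theta\qquad\text{if }0\le s\le\kappa\text{ and }\{|z-s\mathbf e|\le\delta\}\subset B. \tag{3.10}
$$

Let $g_0$ and $g_1$ correspond to $\{|z|<\kappa/4\}$ and $\{|z|\ge\kappa/4\}$. These are uniformly bounded concave functions on $\mathcal I$. Pass to a subsequence along which they converge pointwise and $c-c_0$ converges. Keeping the same names for the limits, we have the exact identity
$$
g=\min(g_0,g_1). \tag{3.11}
$$
By (3.7), $f_{L,a}$ converges to a function $f$, and $\delta^3f(\rho/\delta)-g(\rho)$ is affine.

**Step 2.** We prove (1.4). Put $\phi(\rho)=v_\rho(s(\rho))$, so that $\phi(\rho_*)=0$ and $\phi'(\rho)=s(\rho)^2/2$. Choose $\beta\in(0,\eta)$ so small that the following hold for $|\rho-\rho_*|\le2\beta$:

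- the unique minimizer of $v_\rho$ on $[0,\kappa/4]$ is $0$;
- the unique minimizer of $v_\rho$ on $[\kappa/4,\infty)$ is $s(\rho)$, and $s(\rho)\ge3\kappa/8$;
- $|\phi|\le1/2$ and $|\phi'-\kappa^2/8|\le\eta/4$.

We require $\theta\le\beta\eta/16$. On this interval, (3.9) and (3.10) give $|g_0|\le2\theta$ and $|g_1-\phi|\le2\theta$.

The one-sided derivatives of a concave function lie between its forward and backward difference quotients of step $\beta$. Hence, for $|\rho-\rho_*|\le\beta$,
$$
|g_0'(\rho\pm)|\le\eta/4,\qquad|g_1'(\rho\pm)-\kappa^2/8|\le\eta/2 .
$$
So $g_1-g_0$ increases on this interval with slope at least $\kappa^2/16$. At $\rho_*$ its modulus is at most $4\theta$. It therefore has a unique zero $\rho_c$ in the interval, and $|\rho_c-\rho_*|\le64\theta/\kappa^2<\beta/4$.

By (3.11), near $\rho_c$ the function $g$ equals $g_1$ on the left and $g_0$ on the right. Therefore
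$$
\big|g'(\rho_c-)-g'(\rho_c+)-\kappa^2/8\big|\le3\eta/4 .
$$
This proves (1.4) with $\mu_c=\rho_c/\delta$.

**Step 3.** We prove (1.5). Call $B$ *negligible* if $\liminf(g_B(\rho)-g(\rho))>0$. Finite unions of negligible sets are negligible. By (3.8), it suffices to show that the set $\{\,|\,|z|-s\,|>\eta\}$ is negligible.

Suppose $\rho_*-\beta\le\rho<\rho_c$. Then $\{|z|<\kappa/4\}$ is negligible by Step 2. On the set $\{|z|\ge\kappa/4,\ |\,|z|-s(\rho)|>\eta\}$, the function $v_\rho(|z|)$ exceeds $\phi(\rho)$ by a positive margin. By compactness this margin depends only on $\kappa$ and $\eta$. For $\theta$ small, the set is negligible by (3.9) and (3.10).

Suppose $\rho_c<\rho\le\rho_*+\beta$. Then $\{|z|\ge\kappa/4\}$ is negligible by Step 2. The set $\{\eta<|z|<\kappa/4\}$ is negligible by the same margin argument.

Finally, suppose $\rho\in\mathcal I$ and $|\rho-\rho_*|\ge\beta$. Then $v_\rho$ has a unique global minimizer, which is the number $s$ in (1.5). The margin is again uniform by compactness, and (3.9) and (3.10) apply. ∎

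**Remark 3.5.** The constants in (3.2) do not depend on $M$, and $\mathcal U$ decreases with $M$. Taking $M$ to be a small multiple of $R^4$ therefore gives $\limsup\nu(|z|>R)\lesssim R^{-4}$ for large $R$. Together with (3.1), this shows that the measures in Theorem 1.1 are tight on $\mathcal D'(\mathbb R^3)^n$ as $L\to\infty$ and $a\to0$.

## Appendix A. Some elementary lattice estimates

On the Brillouin zone $[-\pi/\epsilon,\pi/\epsilon]^3$ we have $4\pi^{-2}|\xi|^2\le\omega(\xi)\le|\xi|^2$. Comparison with integrals gives, for $R\ge1$,
$$
\frac1{|\Lambda|}\sum_{0<|\xi|\le R}\omega^{-1}\lesssim R,\qquad\frac1{|\Lambda|}\sum_{|\xi|\ge R}\omega^{-2}\lesssim R^{-1}. \tag{A.1}
$$

**Lemma A.1.** *For $0\le j\le j_*$, $0\le\alpha\le1$ and $t\le j+3$,*
$$
\|S_j\|_{L^\infty}\lesssim r^{-3},\quad\int|S_j|\,d^\alpha\lesssim r^\alpha,\qquad\|\Gamma_j\|_{L^\infty}\lesssim r^{-1},\quad\int|\Gamma_j|\,d^\alpha\lesssim r^{2+\alpha},
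$$
$$
\|\mathcal C_t\|_{L^\infty}\lesssim r^{-1},\qquad\|\mathcal C_t\|_{L^3}\lesssim j+1 .
$$

*Proof.* Apart from the removed zero mode, $S_j$ and $r^{-2}\Gamma_j$ have symbols $h(r^2(1+\omega))$, with $h$ fixed, smooth and compactly supported. Such a symbol is periodic and is supported in a set of volume $O(r^{-3})$. Since $\epsilon\lesssim r$, its derivatives of order $k$ are $O(r^k)$.

Integration by parts bounds the kernel on $\epsilon\mathbb Z^3$ by $Cr^{-3}(1+|y|/r)^{-5}$. Periodizing gives the first line. Removing the zero mode only subtracts $|\Lambda|^{-1}$ from $\Gamma_0$, which preserves these bounds because $d\le1$. Interpolation gives $\|\Gamma_j\|_{L^3}\lesssim1$, and the second line follows by summation. ∎

**Lemma A.2.** *We have $|c-c_0|\lesssim1$ and $|c_2-\gamma|\lesssim1+\log(1/\delta)$. As $\epsilon\to0$ and $|\Lambda|\to\infty$,*
$$
c-c_0\to-\frac1{4\pi},\qquad\Omega_\Lambda(\mathbf m)\to-\frac{\operatorname{tr}\mathbf m^{3/2}}{12\pi}+\frac{\operatorname{tr}\mathbf m}{8\pi}-\frac n{24\pi},
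$$
*uniformly for $\mathbf m\ge0$ in bounded sets.*

*Proof.* We use the standard bound $0\le G_{\epsilon,1}(x)\le Ce^{-|x|/C}/(|x|+\epsilon)$. By the method of images, $\mathcal C=G_{\epsilon,1}+O(|\Lambda|^{-1})$ on the centered fundamental domain. Hence
$$
c-c_0=-\int_{[-\pi/\epsilon,\pi/\epsilon]^3}\frac{d\xi}{(2\pi)^3\,\omega(1+\omega)}+O(|\Lambda|^{-1}),
$$
which is bounded and tends to $-1/(4\pi)$.

The same comparison gives $\gamma=\int G_{\epsilon,1}^3+O(1)$, while $c_2=\int G_{\epsilon,\delta}^3$ by scaling. Moreover,
$$
\Big|\frac{\partial}{\partial m^2}\int G_{\epsilon,m}^3\Big|=3\int G_{\epsilon,m}^2\,(G_{\epsilon,m}*G_{\epsilon,m})\le3\|G_{\epsilon,m}\|_{L^2}^4\lesssim m^{-2}.
$$
Integrating over $m^2\in[\delta^2,1]$ gives the bound on $c_2-\gamma$.

For $\Omega_\Lambda$ it suffices to treat one eigenvalue $x\ge0$. The corresponding function vanishes at $x=1$ and has derivative
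$$
\frac1{2|\Lambda|}\sum_{\xi\ne0}\frac{1-x}{(\omega+x)(\omega+1)} .
$$
By (A.1), this is uniformly bounded for bounded $x$, and it converges for $x>0$ to $(1-\sqrt x)/(8\pi)$. Integrating in $x$ completes the proof. ∎
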